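# The Moment Complexity of Optimal Auctions and the Price of Exact Truthfulness

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many moments of the bidders' value distributions must a seller know to run a nearly optimal dominant-strategy auction? With one bidder or one item, poly(1/η) moments suffice for revenue loss η. We prove that with two bidders and two items, exp(Ω(η^{-1/2})) moments are necessary. We also prove that a doubly exponential number suffices for any number of bidders and items.

The lower bound comes from an instability of exact truthfulness. Even with three bidders, three items and independent values, relaxing the incentive constraints by ε can raise the optimal revenue by Ω(1/log⁴(1/ε)). This answers Open Problems 2 and 3 of Gonczarowski and Weinberg in the negative. For Bayesian incentives, polynomially many samples suffice for an exactly truthful, nearly optimal auction. This answers their Open Problem 1 in the affirmative for additive bidders.

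## 1. Introduction

Giannakopoulos, Poças and Tsigonias-Dimitriadis [GPT] determine how well a seller can do against one additive buyer when only means and variances are known. They close by asking for the "moment complexity" of revenue maximization: does the guarantee converge to optimality as more moments are known, and at what rate? They name multi-item, multi-bidder auctions as the most ambitious extension of their work. We study the first question in the second setting.

### 1.1 Model

There are $n$ additive bidders and $m$ items. Bidder $i$ has values $v_i\in[0,1]^m$. A *prior* is a distribution $F=F_1\times\dots\times F_n$, so bidders are independent but one bidder's values may be correlated. A prior is *fully independent* if all $nm$ values are independent.

An *auction* is a Borel map $v\mapsto(x_i(v),p_i(v))_{i\le n}$ with
$$x_{ij}\ge0,\qquad \sum_i x_{ij}\le1,\qquad 0\le p_i(v)\le v_i\cdot x_i(v).$$
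Thus auctions may be randomized, and they are individually rational (IR). An auction is *ε-DSIC* if, for all $i$, $v$ and $w$,
$$v_i\cdot x_i(v)-p_i(v)\ \ge\ v_i\cdot x_i(w,v_{-i})-p_i(w,v_{-i})-\varepsilon .$$
It is *ε-BIC* for $F$ if this holds in expectation over $v_{-i}\sim F_{-i}$. DSIC and BIC mean $\varepsilon=0$. Let $\mathrm{OPT}_\varepsilon(F)$ be the supremum of the expected revenue $\mathrm{Rev}(M,F)$ over ε-DSIC auctions. Let $\mathrm{OPT}=\mathrm{OPT}_0$, and let $\mathrm{OPT}^B$ be the BIC optimum.

Write $F\sim_N G$ if the moments $\mathbb E\prod_j v_{ij}^{a_j}$ agree for every bidder $i$ and all $0\le a_j\le N$. The worst-case cost of knowing only these moments is
$$\mathrm{Loss}_N=\sup_F\ \inf_{M\text{ DSIC}}\ \sup_{G\sim_N F}\big(\mathrm{OPT}(G)-\mathrm{Rev}(M,G)\big).$$

A *sample-based auction* knows nothing about $F$, but draws a fixed number of samples from $F$ as part of its private randomness. Its incentives and revenue are those of the auction obtained by averaging over the samples. The known ε-BIC-to-BIC reductions work in this model.

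Throughout, $W$ is the Wasserstein-1 distance for the $\ell_1$ norm, and $c,C$ denote positive absolute constants.

### 1.2 Previous results

**Moments.** Moment-based auctions were introduced by Azar and Micali [AM]. Carrasco et al. [C+] characterize the maximin mechanism for one item, one buyer and $N$ moments. With unbounded values, even the entire moment sequence gives no positive approximation guarantee [CRZ]. This is why we bound the values.

**Robustness.** If $n=1$ or $m=1$, a single exactly truthful auction is within a polynomial loss of optimal on a whole neighbourhood of a given prior [BCD]; see also [HN]. With Lemma 2 below, this gives $\mathrm{Loss}_N\le N^{-\Omega(1)}$ in these cases. For $n,m\ge2$, the robust auctions of [BCD] are only approximately truthful. Jiang, Parkes and Wang [JPW] bound $\mathrm{OPT}$ by discretization for a known prior with a density. To my knowledge, it was not known whether $\mathrm{Loss}_N\to0$.

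**Samples.** Gonczarowski and Weinberg [GW] learn nearly optimal ε-BIC and ε-DSIC auctions for fully independent priors from polynomially many samples. They pose three problems, each "even" for additive bidders.

1. Can an ε-BIC auction be made exactly BIC, with loss $\mathrm{poly}(\varepsilon)\mathrm{poly}(n,m)$, using polynomially many samples? They call this their main open problem.
2. Is $\mathrm{OPT}_\varepsilon(F)-\mathrm{OPT}(F)$ at most $\mathrm{poly}(\varepsilon)$?
3. Can an ε-DSIC auction be made exactly DSIC, with such a loss, using polynomially many samples?

The Bayesian analogue of Problem 2 is true [DW, RW]. The general reductions [DW, RW, COVZ] use a number of samples exponential in $m$.

### 1.3 New results

**Theorem 1 (lower bounds).** The following hold for all large $N$ and all small $\varepsilon,\eta>0$.

**(a)** If $n,m\ge2$, then $\mathrm{Loss}_N\ge c/\log^2N$. If $n=m=3$ and only fully independent priors are considered, the loss is still at least $c/\log^4N$.

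**(b)** For $n=m=2$, some prior has $\mathrm{OPT}_\varepsilon-\mathrm{OPT}\ge c/\log^2(1/\varepsilon)$. For $n=m=3$, some fully independent prior has $\mathrm{OPT}_\varepsilon-\mathrm{OPT}\ge c/\log^4(1/\varepsilon)$.

**(c)** For $n=2$ and $m=3$, a sample-based auction that is DSIC and within $\eta$ of $\mathrm{OPT}$ for every prior needs $\exp(c/\sqrt\eta)$ samples.

Part (b) answers Problems 2 and 3 negatively, even for a seller who knows the prior exactly. In both cases of (a), the robust approximation ratio of [GPT] is at least $1+c/\log^2N$.

**Theorem 2 (exactly truthful robustness).** Let $0<\eta<1$ and $\varepsilon=\exp(-\exp(Cn^2m^3/\eta^2))$. For every prior $F$ and every ε-DSIC auction $M$, there is a DSIC auction $M'$ such that
$$\mathrm{Rev}(M',G)\ge \mathrm{Rev}(M,F)-\eta\qquad\text{whenever }W(F,G)\le\varepsilon .$$

**Corollary.** With $\varepsilon$ as in Theorem 2:

- $\mathrm{OPT}_\varepsilon(F)\le\mathrm{OPT}(F)+\eta$ for every prior $F$.
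- $|\mathrm{OPT}(F)-\mathrm{OPT}(G)|\le\eta$ for priors with $W(F,G)\le\varepsilon$.
- $\mathrm{Loss}_N\le\eta$ for $N\ge(nm/\varepsilon)^2$.
- $(nm/\varepsilon)^{O(m)}$ samples suffice to learn a DSIC auction with expected loss at most $4\eta$.

So for all $n,m\ge2$, the least $N$ with $\mathrm{Loss}_N\le\eta$ satisfies
$$\exp\big(c/\sqrt\eta\big)\ \le\ N\ \le\ \exp\exp\big(Cn^2m^3/\eta^2\big).$$

**Theorem 3 (Bayesian incentives).** There is a sample-based auction using $\mathrm{poly}(n,m,1/\eta)$ samples that, for every fully independent prior $F$, is exactly BIC and earns at least $\mathrm{OPT}^B(F)-\eta$. For general priors, $(nm/\eta)^{O(m)}$ samples suffice.

An ε-BIC auction earns at most $\mathrm{OPT}^B+2n\sqrt{m\varepsilon}$ ([RW], as stated in [GW, Theorem 2]). Theorem 3 therefore answers Problem 1 positively for additive bidders. It also shows that the setting of Theorem 1(c) needs only $\mathrm{poly}(1/\eta)$ samples under Bayesian incentives.

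## 2. Two preliminary facts

**Lemma 1.** An ε-DSIC auction that is defined on a product $D_1\times\dots\times D_n$ of Borel type sets, and takes finitely many values, extends to an ε-DSIC auction on the whole cube.

*Proof.* If exactly one report $v_i$ lies outside its set, let bidder $i$ take her favourite option among $(0,0)$ and $\{(x_i,p_i)(w,v_{-i}):w\in D_i\}$. Give the others nothing. If two or more reports lie outside their sets, sell nothing. Each bidder now faces either her old menu or only the null option. ∎

**Lemma 2.** If $F\sim_NG$, then $W(F,G)\le nm/\sqrt N$.

*Proof.* A 1-Lipschitz function on $[0,1]^{nm}$ is within $nm/(2\sqrt N)$ of its Bernstein polynomial of degree $N$ in each variable. That polynomial has the same mean under $F$ and $G$. ∎

## 3. The lower bounds

One bidder, $Y$, will have a two-dimensional type. If her distribution has an atom at a known point, the seller can price so that this type is exactly indifferent. The seller can then break her ties in a way that permits a slightly more profitable auction among the other bidders.

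If the atom is smeared over a square of side $\delta$, this tie-breaking must instead come from the gradients of her utility functions. We show that it cannot then be switched off between scale $\delta$ and scale 1 without losing $\Omega(1/\log^2(1/\delta))$ in revenue. We choose the extra profit to be smaller than this loss.

In this section values lie in $[0,H]$, and we divide by $H$ at the end. For $j\in\{1,2\}$, write $\bar j=3-j$.

### 3.1 A rigidity estimate

Fix a large integer $L$. Put $r_k=2^{-k}$ and $\delta=r_L$. Let $\omega_k$ be the symmetric triangular density on $[r_k,2r_k]$. Define densities on $[0,2]$ by
$$h=\frac1{L+1}\sum_{k=0}^L\frac{\mathbf 1_{[0,2r_k]}}{2r_k},\qquad f=0.49\,\omega_L+0.49\,\omega_0+0.02\,h .$$
Note that $f\ge 0.02h\ge 1/(100(L+1))$ on $[0,2]$.

**Lemma 3.** Let $\varphi_1,\varphi_2$ be Lipschitz on $[0,2]^2$. Let $\ell,e$ be bounded and measurable, and suppose that for $j=1,2$, almost everywhere,
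$$|\partial_j\varphi_j-\ell|\le e,\qquad |\partial_{\bar j}\varphi_j|\le e .$$
Then
$$\big|\mathbb E_{\omega_L\otimes\omega_L}\ell-\mathbb E_{\omega_0\otimes\omega_0}\ell\big|\le CL^2\,\mathbb E_{f\otimes f}\,e .$$

*Proof.* Let $\mu(k,l)=\mathbb E_{\omega_k\otimes\omega_l}\ell$ and $\Omega(t)=\int_0^t(\omega_{k+1}-\omega_k)$. Both $\omega_k$ and $\Omega$ vanish outside $(0,2r_k)$. Integrating by parts once in each variable gives
$$\iint\omega_k(y_1)\Omega'(y_2)\,\partial_1\varphi_1=\iint\omega_k'(y_1)\Omega(y_2)\,\partial_2\varphi_1 .$$
Both weights are at most $Cr_k^{-2}$ in absolute value. Replacing $\partial_1\varphi_1$ by $\ell$ on the left, we obtain
$$|\mu(k,k+1)-\mu(k,k)|\le Cr_k^{-2}\int_{[0,2r_k]^2}e .$$
The same argument with $\varphi_2$ gives the same bound for $|\mu(k+1,k+1)-\mu(k,k+1)|$. Sum over $k<L$ and use
$$\sum_{k=0}^L r_k^{-2}\mathbf 1_{[0,2r_k]^2}\le4(L+1)^2\,h\otimes h\le CL^2\,f\otimes f.\qquad∎$$

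### 3.2 The other bidders

A *market* is a set of independent bidders, other than $Y$, with finite type sets. A *context* $\theta$ is a profile of their types, and $\pi(\theta)$ is its probability.

A *plan* consists of a DSIC and IR auction for the market on these type sets, together with amounts $a(\theta)\in[0,1]^2$ of items 1 and 2 set aside for $Y$. The combined allocation must be feasible. Payments of either sign are allowed. The *score* of a plan is
$$\Pi=\mathbb E_\theta\big[\text{market payments}+a_1(\theta)+a_2(\theta)\big].$$

**Lemma 4.** There is an absolute constant $\kappa>0$ such that, for every small $\Delta>0$, there are two markets:

- Market I has one bidder, two items and $H=3$.
- Market II has two bidders, three items, fully independent values and $H=O(1/\Delta)$.

Each market has a number $B\in[3,11]$, a bit $g$, four distinct contexts $A_1,A_1',A_2,A_2'$ of probability at least $\kappa$, and sets of contexts $T_1,T_2$ with $A_{\bar j}\notin T_j$, such that the following hold.

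**(i)** Every plan has a number $\ell\in[-1,1]$, a fixed linear function of its allocations, with
$$\Pi\le B+\Delta\ell-\kappa e+0.01\Delta,$$
where
$$e=\sum_{j=1}^2\Big(|a_j(A_j)-a_j(A_j')-\ell|+|a_{\bar j}(A_j)-g|+a_{\bar j}(A_j')\Big).$$

**(ii)** There are five plans with nonnegative payments, indexed by $\sigma\in\{0,1\}^2$ and by $*$. In all five, $a_j(A_{\bar j})=g$, and $a_j=0$ at every other context outside $T_j$. Plan $\sigma$ has $a_j=\sigma_j$ on $T_j$ and score at least $B-0.01\Delta$. Plan $*$ has score at least $B+0.99\Delta$.

*Proof for Market I.* Put $\gamma=(1-\Delta)/4$ and $\beta=(\gamma+\Delta)/2$. The bidder's types are:

| Type | $A_1=(2,0)$ | $A_2=(0,2)$ | $A_1'=(2,3)$ | $A_2'=(3,2)$ | $(3,3)$ |
|---|---|---|---|---|---|
| Probability | $\gamma$ | $\gamma$ | $\beta$ | $\beta$ | $\gamma$ |

Set $g=1$ and $T_j=\{A_j,A_j'\}$. Given a plan with allocation $x$ and utility $u$, put
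$$s_j=x_j(A_j),\qquad t_j=x_j(A_j'),\qquad \ell_j=t_j-s_j,\qquad \ell=(\ell_1+\ell_2)/2 .$$
Type $A'_{\bar j}$ can imitate $A_j$, so $u(A'_{\bar j})\ge s_j$. Type $(3,3)$ can imitate either $A_j'$, so
$$u(3,3)\ge\max(s_2+t_1,\ s_1+t_2)=\tfrac12(s_1+s_2+t_1+t_2)+\tfrac12|\ell_1-\ell_2| .$$

The score is $\mathbb E\sum_j(v_jx_j+a_j)-\mathbb Eu$. Let $w_j=1-x_j-a_j\ge0$ be the unsold amount of item $j$. Then $v_jx_j+a_j$

- is at most $3-2a_j$ if $v_j=3$;
- equals $1+x_j-w_j$ if $v_j=2$;
- equals $1-(1-a_j)$ if $v_j=0$.

The constants contribute $B=10\gamma+8\beta$. The coefficient of $s_j$ is $\gamma-\beta-\gamma/2=-\Delta/2$, and that of $t_j$ is $\beta-\gamma/2=\Delta/2$. Hence
$$\Pi\le B+\Delta\ell-\tfrac\gamma2|\ell_1-\ell_2|-\sum_j\Big(\gamma\big[w_j(A_j)+1-a_{\bar j}(A_j)\big]+\beta\big[w_j(A_j')+2a_{\bar j}(A_j')\big]\Big).$$
Since $a_j(A_j)-a_j(A_j')=\ell_j-w_j(A_j)+w_j(A_j')$, this proves (i).

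For (ii), plan $\sigma$ posts price $2+\sigma_j$ for item $j$. Plan $*$ offers only the bundle, at price 5. The bidder buys when indifferent, and everything left goes to $Y$. All the inequalities above are then equalities, and the scores are $B$ and $B+\Delta$.

*Proof for Market II.* We call the two bidders the *coupler* and the *supplier*.

- The coupler's type is a uniformly random set $I\subseteq\{1,2,3\}$. Her value for item $j$ is $b_j+3\cdot\mathbf 1[j\in I]$, where $b=(2,2,1+16\Delta)$.
- The supplier values each of items 1 and 2 at $H=1/q$ with probability $q$, and at 2 otherwise. He values item 3 at $2z$, where $z$ is a fair bit.

All six values are independent, and $q$ is a small constant multiple of $\Delta$. Call the supplier *ordinary* if neither of his first two values is $H$. Write ordinary contexts as $(I,z)$. With $I_j=\{1,2,3\}\setminus\{j\}$, set
$$A_j=(I_j,1),\qquad A_j'=(I_j,0),\qquad g=0,\qquad T_j=\{(I,z):j\notin I\}.$$

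Given a plan, let $x$ and $s$ be the allocations of the coupler and the supplier. Put $t_j(z)=x_j(I_j,z)$, $t^*(z)=\max_{j\le3}t_j(z)$ and $\ell=t_3(0)$. We bound payments by virtual values, in the style of [CDW, Y].

*The coupler.* Fix $z$. Type $I$ can imitate $I\setminus\{j\}$, so her utility is at least $3\max_{j\in I}x_j(I\setminus\{j\},z)$. Bound the maximum below by the average, except when $I=\{1,2,3\}$. Her expected payment is then at most
$$\mathbb E_I\sum_j\phi_j(I)x_j(I,z)-\frac18\sum_{j=1}^3\big(t^*(z)-t_j(z)\big),\tag{1}$$
where $\phi_j(I)=b_j+3$ for $j\in I$, and $\phi_j(I)=b_j-3/(|I|+1)$ for $j\notin I$.

*The supplier.* Fix $I$. An ordinary type pays at most $2s_1+2s_2+2zs_3\le6$. A type with value $H$ for item $j$ alone can imitate either ordinary type, so he pays at most $H(1-\max_zs_j(I,z))+10$. Types with two values $H$ contribute $O(q)$. His expected payment is therefore at most
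$$2+\mathbb E_z[s_1+s_2+2zs_3]-\frac12\sum_{j=1}^2|s_j(I,0)-s_j(I,1)|+O(q).\tag{2}$$

The coupler and $a$ contribute at most $O(q)$ to the score in non-ordinary contexts. Now add (1), (2) and $\mathbb E[a_1+a_2]$, and bound the linear terms item by item.

- For $j\le2$, the term $\phi_jx_j+s_j+a_j$ is at most $5-4a_j$ if $j\in I$, and at most 1 otherwise. If $I=I_j$, it equals $1-w_j$, where $w_j$ is the unsold amount.
- The term $\phi_3x_3+2zs_3$ is at most $4+16\Delta$ if $3\in I$, and at most $2z$ if $3\notin I$ and $I\ne I_3$. It equals $16\Delta\ell$ at $(I_3,0)$, and it is at most $2-t_3(1)$ at $(I_3,1)$.

Put $B=10.5+8\Delta$. We get $\Pi\le B+\Delta\ell+O(q)-c\Sigma$, where $\Sigma$ is the sum of the following nonnegative quantities:

- $a_{\bar j}$ and $w_j$, at both $A_j$ and $A_j'$, for $j\le2$;
- $|s_j(A_j)-s_j(A_j')|$, for $j\le2$;
- $t_3(1)$, and all the differences $t^*(z)-t_j(z)$.

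For $j\le2$,
$$a_j(A_j)-a_j(A_j')-\ell=\big(t_j(0)-t_3(0)\big)-t_j(1)+\big(s_j(A_j')-s_j(A_j)\big)+\big(w_j(A_j')-w_j(A_j)\big).$$
Also $t_j(1)\le t_3(1)+(t^*(1)-t_3(1))$. Hence $e\le C\Sigma$, which proves (i).

For (ii), all five plans give nothing to the coupler or to $Y$ unless the supplier is ordinary. If he is ordinary, the coupler is offered each item $j$ at price $b_j+3$. The supplier is offered item 3 at price 2 whenever $3\notin I$. Both buy when indifferent.

For each $j\le2$, the supplier also chooses between probability $s_j$ at price $2s_j$ and the whole item at price $2s_j+H(1-s_j)$. He takes the whole item exactly when his value is $H$. This earns $1+s_j$ in expectation.

In plan $\sigma$, set $s_j=(1-\sigma_j)\mathbf 1[j\notin I]$, and $a_j=\sigma_j$ on $T_j$. Up to $O(q)$, the coupler pays $7+8\Delta$, the supplier's and $Y$'s shares of items 1 and 2 contribute 3, and the supplier pays $1/2$ for item 3. The score is $B-O(q)$.

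In plan $*$, set $s_1=s_2=0$. When the supplier is ordinary and $z=0$, also offer the coupler the grand bundle at price $b_1+b_2+b_3+6$. She takes it when $|I|\ge2$. In ordinary contexts, $Y$ receives what is left of items 1 and 2. Compare this with plan $(1,1)$ at $z=0$. The top type pays 3 less, each type $I_j$ pays $b_j$ more, and $Y$ loses one unit at each of $I_1$ and $I_2$. The score increases by
$$\frac{(1-q)^2}{16}\,(-3+b_1+b_2+b_3-2)=(1-q)^2\Delta .$$

In each plan the allocation is feasible, and each bidder takes a best option from a menu that depends only on the other's report. This proves (ii). ∎

### 3.3 The revenue gap

Take either market, with $\Delta=c_0/L^2$ for a small absolute constant $c_0$. Put $\tau=\Delta/\kappa$. Bidder $Y$ has a type $y\in[0,2]^2$. She values item $j\le2$ at $1-\tau y_j$, and any other item at 0. Set
$$B'=B-2\tau g\big(\pi(A_1)+\pi(A_2)\big).$$

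**Lemma 5.** If $y\sim f\otimes f$, every DSIC and IR auction earns at most $B'+0.05\Delta$. This holds even if negative payments are allowed.

*Proof.* For each $y$, the auction induces a plan with quantities $\Pi(y)$, $\ell(y)$ and $e(y)$. Let $U_\theta(y)\ge0$ be $Y$'s utility in context $\theta$. By truthfulness, $U_\theta$ is convex and Lipschitz, and $-\tau a(\theta)$ is a subgradient of it at $y$. The revenue given $y$ is
$$\Pi(y)-\mathbb E_\theta\big[\tau\,y\cdot a(\theta)+U_\theta(y)\big].$$
All subtracted terms are nonnegative. We keep two disjoint groups of them.

First, item $j$ at the contexts $A_j$ and $A_j'$ contributes at least
$$\tau\kappa\, y_j\big(a_j(A_j)+a_j(A_j')\big)\ge\Delta y_j(|\ell|-e).$$

Second, suppose $g=1$. At $\theta=A_{\bar j}$ we have $a_j\ge1-e$. Integrating the subgradient from $y_j$ to 2 gives
$$\tau y_ja_j+U_\theta(y)\ge2\tau-2\tau e(y)-\tau\int_0^2e\,dy_j .$$
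The last integral has expectation at most $100(L+1)\,\mathbb Ee$, by the lower bound on $f$.

With Lemma 4(i), the expected revenue is therefore at most
$$B'+0.01\Delta+\Delta\,\mathbb E\big[\ell-(y_1+y_2)|\ell|\big]-(\kappa-CL\Delta)\,\mathbb Ee .\tag{3}$$

Split $f\otimes f$ into its mixture components. The integrand $\ell-(y_1+y_2)|\ell|$ is

- at most $\ell$ under $\omega_L\otimes\omega_L$;
- at most $-\ell$ under $\omega_0\otimes\omega_0$, where $y_1+y_2\ge2$;
- at most 0 under $\omega_0\otimes\omega_L$ and $\omega_L\otimes\omega_0$;
- at most 1 under the components involving $h$, whose total weight is at most $0.04$.

The functions $\varphi_j=(U_{A_j'}-U_{A_j})/\tau-g\,y_{\bar j}$ satisfy the hypotheses of Lemma 3, by the definition of $e$. Hence
$$\mathbb E\big[\ell-(y_1+y_2)|\ell|\big]\le0.04+CL^2\,\mathbb Ee .$$
For small $c_0$, the total coefficient of $\mathbb Ee$ in (3) is negative. ∎

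**Lemma 6.** For every $\xi\in[\delta,2\delta]^2$, there is a DSIC auction $M_\xi$ whose revenue given $y$ is at least
$$B'-0.02\Delta+\Delta\cdot\mathbf 1[y=\xi].$$

*Proof.* Use plan $*$ if $y=\xi$. Otherwise use plan $\sigma$ with $\sigma_j=\mathbf 1[y_j\le\xi_j]$. Charge $Y$ a unit price for item $j$ of $1-\tau\xi_j$ in the contexts of $T_j$, and of $1-2\tau$ at $A_{\bar j}$.

Outside $T_j$, her allocation of item $j$ does not depend on her report and gives her nonnegative utility. In $T_j$, she receives an optimal amount at the posted price. In particular, at $y=\xi$ she is indifferent among all amounts. The market bidders face a DSIC auction for each $y$. So $M_\xi$ is DSIC and IR, and Lemma 1 extends it to all reports.

Its revenue is at least the score minus $(B-B')+4\tau\delta$. For large $L$, we have $4\tau\delta\le0.01\Delta$. ∎

Since $0.49^2>0.24$, the auction $M_\xi$ earns at least $B'+0.22\Delta$ whenever $\Pr[y=\xi]\ge0.49^2$.

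### 3.4 Proof of Theorem 1

After division by $H$, a gap of order $\Delta$ becomes $\Omega(L^{-2})$ for Market I and $\Omega(L^{-4})$ for Market II. Larger $n$ and $m$ are handled by adding bidders and items of value zero.

**Part (b).** Let $L=\lceil\log_2(1/\varepsilon)\rceil$ and $y\sim f\otimes f$. Modify $M_{(2\delta,2\delta)}$ by using plan $*$ on all of $[\delta,2\delta]^2$.

A type in this square values each item at or above its price, and by at most $\tau\delta$ more in the contexts of $T_j$. So the auction remains IR, and misreporting gains at most $2\tau\delta\le\varepsilon$. The square has probability at least $0.49^2$, so the revenue is at least $B'+0.22\Delta$. By Lemma 5, the gap is at least $0.17\Delta$.

**Part (a).** Let $L=\lceil5\log_2N\rceil$. We replace $\omega_L$ by an atom and then correct the moments.

Let $P_k$ be the Legendre polynomials translated to $[0,2]$. They satisfy $\int_0^2P_k^2=2/(2k+1)$, $|P_k|\le1$ and $|P_k'|\le k(k+1)/2$. For $s\in[\delta,2\delta]$, put
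$$d_s(t)=\sum_{k=1}^N\frac{2k+1}2\big(\mathbb E_{\omega_L}P_k-P_k(s)\big)P_k(t),$$
$$f_s=0.49\,\big(\text{unit mass at }s+d_s\big)+0.49\,\omega_0+0.02\,h .$$
We have $\int d_s=0$, and $|d_s|\le2\delta N^4\le2/N\le0.02h$ for large $N$. So $f_s$ is a probability distribution. By orthogonality, it has the same first $N$ moments as $f$. The average of $f_s$ over $s\sim\omega_L$ is exactly $f$.

Let $F_\xi$ be the prior consisting of the market and $y\sim f_{\xi_1}\otimes f_{\xi_2}$. All these priors have the same moments, and $\mathrm{OPT}(F_\xi)\ge B'+0.22\Delta$ by Lemma 6.

As in [GPT], we now average over priors. For $\xi\sim\omega_L\otimes\omega_L$, Lemma 5 gives
$$\mathbb E_\xi\,\mathrm{Rev}(M,F_\xi)\le B'+0.05\Delta$$
for every DSIC auction $M$. So $M$ loses at least $0.17\Delta$ on some $F_\xi$. Since $B'=\Theta(1)$, its approximation ratio there is $1+\Omega(L^{-2})$.

**Part (c).** Use Market I, and add a third item that only $Y$ values. Put
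$$\lambda=0.01\Delta,\qquad J=\big\lfloor\sqrt{\lambda/(4\tau\delta)}\big\rfloor=\Theta(2^{L/2}).$$
Bidder $Y$ has a uniformly random label $k\in\{1,\dots,J\}$ and values item 3 at $\lambda k/J$. The prior $F^\xi$ has hidden parameters $\xi=(\xi^1,\dots,\xi^J)$, each in $[\delta,2\delta]^2$. Given $k$, the coordinates $y_1,y_2$ are independent. The law of $y_j$ is $f$ with $\omega_L$ replaced by a unit mass at $\xi^k_j$.

A seller who knows $\xi$ responds to the report $(y,k)$ by running $M_{\xi^k}$ and selling item 3 with probability $k/J$ at price $\lambda(k/J)^2/2$. A false label costs $Y$ at least $\lambda/(2J^2)$ on item 3. It gains her at most $2\tau\delta\le\lambda/(2J^2)$ on the other items. This auction is therefore DSIC, and
$$\mathrm{OPT}(F^\xi)\ge B'+0.22\Delta .$$

Now consider a sample-based auction with $T$ samples that is DSIC for every prior. Let $M^\xi$ be its average under $F^\xi$. Draw the $\xi^k$ independently from $\omega_L\otimes\omega_L$.

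Fix $k$, and let $\xi'$ be $\xi$ with $\xi^k$ redrawn. The samples from $F^\xi$ and $F^{\xi'}$ can be coupled to agree unless one of them has label $k$. So the payments of $M^\xi$ and $M^{\xi'}$ differ by at most $CT/J$ everywhere.

The auction $M^{\xi'}$ is DSIC and independent of $\xi^k$. Restrict it to label $k$, and subtract from $Y$'s payment her value for her share of item 3, which is at most $\lambda$. The result is a DSIC and IR auction for items 1 and 2. Averaging over $\xi^k$ makes $y\sim f\otimes f$, so Lemma 5 applies to it. Averaging over $k$ as well,
$$\mathbb E_\xi\,\mathrm{Rev}(M^\xi,F^\xi)\le B'+0.06\Delta+CT/J .$$
A loss of at most $0.1\Delta$ on every $F^\xi$ thus forces $T\ge c\Delta J=2^{\Omega(L)}$. Take $L=\lfloor c/\sqrt\eta\rfloor$. ∎

## 4. Exactly truthful robustness

A natural way to make an auction robust is to replace each report by a nearby sample from the model prior, as in [BCD]. This preserves feasibility and revenue, but not truthfulness.

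We show that resampling at a *random scale*, chosen among widely separated scales, gives an allocation rule uniformly close to an exactly truthful one. Because the error is uniform, scaling all allocations down slightly restores feasibility.

### 4.1 Resampling

Let $F$ be a distribution on $V=[0,1]^m$. Fix a smooth $\chi\ge0$, supported in $[-1,1]$, with $\sum_{a\in\mathbb Z}\chi(s-a)=1$. For $a\in\mathbb Z^m$, put $\chi_a(v)=\prod_j\chi(v_j/r-a_j)$.

Let $\nu_a$ be $F$ reweighted by $\chi_a$ and normalized. If $\int\chi_a\,dF=0$, let $\nu_a$ be a unit mass at a point of $V$ where $\chi_a>0$. Indices with no such point are omitted. Define the Markov kernel
$$S_r(v,\cdot)=\sum_a\chi_a(v)\,\nu_a .$$
Three properties follow directly from the definition.

- It moves each coordinate by at most $2r$.
- It preserves $F$.
- If $|\psi|\le1$, the first and second partial derivatives of $S_r\psi$ are bounded by $C/r$ and $C/r^2$.

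The constants do not depend on $m$, because $\chi_a$ is a product.

For an integer $K\ge1$ and a large absolute constant $C_1$, set
$$r_1=\frac1{C_1m^2K},\qquad r_{k+1}=r_k^3,\qquad S_k=S_{r_k},\qquad S=\frac1K\sum_{k=1}^KS_k,\qquad \alpha=5\sqrt{m/K}.$$

**Lemma 7.** Let $(x,p)$ be an ε-DSIC auction for one bidder, with $\varepsilon\le r_K$. There is an exactly truthful rule $(x',p')$ with $x'\ge0$ and $0\le p'(v)\le v\cdot x'(v)$ such that, for every $v\in V$,
$$\|x'(v)-Sx(v)\|_\infty\le\alpha,\qquad p'(v)\ge Sp(v)-2m\alpha .$$
The coordinates of $x'$ may exceed 1. The rule $(x',p')$ is continuous, and depends continuously on $(x,p)$ in the supremum norm.

*Proof.* For $z\in\mathbb R^m$, let $u(z)=\sup_{w\in V}(z\cdot x(w)-p(w))$. This function is convex, its subgradients lie in $[0,1]^m$, and $u(0)=0$.

If $\|w-v\|_\infty\le2r_k$, then ε-truthfulness at $w$ gives $v\cdot x(w)-p(w)\ge u(v)-\varepsilon-4mr_k$. Averaging over $w\sim S_k(v,\cdot)$,
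$$v\cdot S_kx(v)-S_kp(v)\ge u(v)-5mr_k .\tag{4}$$
Since $u(z)\ge z\cdot S_kx(v)-S_kp(v)$, it follows that
$$u(z)\ge u(v)+(z-v)\cdot S_kx(v)-5mr_k\qquad\text{for all }z .\tag{5}$$

Let $u_k$ be the convolution of $u$ with the probability density $\prod_jr_k^{-1}\chi(s_j/r_k)$. Then $u_k$ is smooth and convex, $|u_k-u|\le mr_k$, and $\nabla u_k\in[0,1]^m$. The first and second partial derivatives of $\nabla u_k$ are bounded by $C/r_k$ and $C/r_k^2$.

Starting from $d_1=0$, define smooth maps on $V$ by
$$z_k(v)=v+r_kd_k(v),\qquad y_k=(\nabla u_k)\circ z_k,\qquad d_{k+1}=d_k+S_kx-y_k .$$
Thus $d_k$ is the allocation error accumulated at the coarser scales. At scale $k$ we shift the type in the direction of that error.

*Step 1: the errors cancel.* By convexity and (5),
$$r_k\,d_k\cdot y_k\ \ge\ u_k(z_k)-u_k(v)\ \ge\ r_k\,d_k\cdot S_kx-7mr_k .$$
So $d_k\cdot(S_kx-y_k)\le7m$. Since $\|S_kx-y_k\|_2^2\le m$, we get
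$$\|d_{k+1}\|_2^2\le\|d_k\|_2^2+15m$$
at every point. This is the potential argument of Blackwell's approachability theorem [B]. It yields
$$\Big\|Sx-\frac1K\sum_ky_k\Big\|_\infty\le\frac{\|d_{K+1}\|_2}K\le4\sqrt{m/K}.\tag{6}$$

*Step 2: the shifts have small curvature.* Let $[\psi]$ denote the largest absolute value on $V$ of a component of $\psi$ or of one of its partial derivatives of order at most 2. Put $\beta=1/(20m^2K)$. We claim that $r_k[d_k]\le\beta$ for all $k$.

This holds for $k=1$. Suppose it holds up to $k$. For $l\le k$, every first or second partial derivative of $z_l$ has $\ell_1$ norm at most 2. The chain rule then gives $[y_l]+[S_lx]\le Cr_l^{-2}$. Summing over $l\le k$ gives $[d_{k+1}]\le2Cr_k^{-2}$. Hence $r_{k+1}[d_{k+1}]\le2Cr_k\le\beta$ if $C_1$ is large. We may also assume $r_1\le\beta$.

*Step 3: a convex utility function.* Define
$$U_k(v)=u_k(z_k(v))+\tfrac12m^2\beta\|v\|_2^2+m\beta\sum_jv_j .$$
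The Hessian of $u_k\circ z_k$ is a positive semidefinite matrix plus $r_k\sum_jy_{k,j}\nabla^2d_{k,j}$. The latter has entries at most $m\beta$ in absolute value, so its operator norm is at most $m^2\beta$. Thus $U_k$ is convex. Step 2 also gives
$$0\le\partial_jU_k-y_{k,j}\le3m^2\beta,\qquad|U_k-u|\le4m^3\beta .$$

Let $U=\frac1K\sum_kU_k$, and define
$$x'=\nabla U,\qquad p'(v)=v\cdot\nabla U(v)-U(v)+U(0).$$
Since $U$ is convex and nondecreasing, this rule is truthful and satisfies $0\le p'\le v\cdot x'$. By (6), $\|x'-Sx\|_\infty\le\alpha$. By (4),
$$p'\ \ge\ v\cdot Sx-u(v)-m\alpha-8m^3\beta\ \ge\ Sp-m\alpha-13m^3\beta\ \ge\ Sp-2m\alpha .$$

Finally, $u$ depends continuously on $(x,p)$, uniformly on compact sets. So do $u_k$, $S_kx$ and all their derivatives, and hence so does $(x',p')$. ∎

### 4.2 Proof of Theorem 2

Take $K=\lceil400n^2m^3/\eta^2\rceil$, so that $4nm\alpha\le\eta$. If the constant in the theorem is large enough, then $\varepsilon\le r_K^2$. Let $S^i$ be the kernel built from $F_i$, and let $\mathbf S=S^1\otimes\dots\otimes S^n$.

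Fix $i$ and $v_{-i}$. Average bidder $i$'s rule $(x_i,p_i)(\cdot,w_{-i})$ over independent $w_l\sim S^l(v_l,\cdot)$ for $l\ne i$. The result is an ε-DSIC auction for one bidder, and it depends continuously on $v_{-i}$. Apply Lemma 7 to it. We obtain continuous rules $(x_i',p_i')$, exactly truthful and IR for every $v_{-i}$, with
$$x'_{ij}\le\mathbf Sx_{ij}+\alpha,\qquad p_i'\ge\mathbf Sp_i-2m\alpha .$$

In particular, $\sum_ix'_{ij}\le1+n\alpha$ at every profile. Dividing all allocations and payments by $1+n\alpha$ gives a DSIC auction $M'$. Let $P=\sum_ip_i\le m$. The revenue of $M'$ at $v$ is at least $\mathbf SP(v)-3nm\alpha$.

The kernel $\mathbf S$ preserves $F$, so $\mathbb E_F\mathbf SP=\mathrm{Rev}(M,F)$. The function $\mathbf SP$ is $(Cm/r_K)$-Lipschitz. If $W(F,G)\le r_K^2$, its means under $F$ and $G$ differ by at most $Cmr_K\le m\alpha$. The total loss is at most $4nm\alpha\le\eta$. ∎

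*Proof of the Corollary.* The first two statements are immediate from Theorem 2.

For moments, choose a prior in the given moment class whose optimal revenue is arbitrarily close to the supremum over the class. Apply Theorem 2 to a nearly optimal auction for it. By Lemma 2, the guarantee covers the whole class.

For samples, round the samples to a fine grid, and let $\hat F$ be the product of the bidders' empirical distributions. With $(nm/\varepsilon)^{O(m)}$ samples, $W(F,\hat F)\le\varepsilon$ with probability at least $1-\eta/m$. Apply Theorem 2 to an auction within $\eta$ of optimal for $\hat F$, and use the second statement. ∎

## 5. Exact Bayesian truthfulness from few samples

The proof of Theorem 3 has two stages. We first learn a truthful interim menu for each bidder, together with a feasible allocation rule that slightly oversupplies it. We then discard exactly the excess.

Discarding allocation to reach a target probability is a familiar device (see, e.g., [A]). So is hiding a report among samples [HKM]. Here we hide the *opponents'* reports among samples, which makes the correction exact with a fixed sample size.

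We use one published result [BCD, Table 1]. Suppose each bidder's distribution on $[0,H]^m$ changes by at most $d$ in Prokhorov distance. Then $\mathrm{OPT}^B$ changes by $O(n\xi+n\sqrt{mH\xi})$, where $\xi=O(nmHd+m\sqrt{nHd})$. Prokhorov distance is at most $\sqrt W$. So for priors with values in $[0,2]$,
$$|\mathrm{OPT}^B(F)-\mathrm{OPT}^B(G)|\le\mathrm{poly}(n,m)\,W(F,G)^{1/8}.\tag{7}$$

**Stage 1: menus.** Fix a small $\rho\le1/(2n)$. Round a first batch of samples to a fine grid, and let $\hat F$ be the product of the $nm$ empirical marginals. With $\mathrm{poly}(n,m,1/\rho)$ samples,
$$W(F,\hat F)\le\rho^3\tag{8}$$
holds with probability at least $1-\rho$. For general priors, use each bidder's joint empirical distribution and $(nm/\rho)^{O(m)}$ samples.

Let $\zeta$ be uniform on $[0,\rho]^{nm}$. Let $G$ be the law of $v+\zeta$ for $v\sim\hat F$. Choose an auction $(x,p)$ on $[0,2]^{nm}$ that is BIC for $G$ and within $\rho$ of optimal. Let $X_i$, $P_i$ and $u_i$ be its interim allocation, payment and utility under $G$. Define
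$$\bar x_{ij}(v)=(1-n\rho)\,\mathbb E_\zeta x_{ij}(v+\zeta)+\rho,$$
$$\bar X_i(t)=(1-n\rho)\,\mathbb E_\zeta X_i(t+\zeta_i),\qquad \bar U_i(t)=(1-n\rho)\,\mathbb E_\zeta u_i(t+\zeta_i),$$
$$\bar P_i(t)=t\cdot\bar X_i(t)-\bar U_i(t)+\bar U_i(0).$$

The allocation rule $\bar x$ is feasible. The vector $\bar X_i(t)\ge0$ is a subgradient of the convex function $\bar U_i$. So the menu $(\bar X_i,\bar P_i)$ is exactly truthful, with $0\le\bar P_i(t)\le t\cdot\bar X_i(t)$. Since $\bar U_i(0)\ge0$,
$$\bar P_i(t)\ge(1-n\rho)\,\mathbb E_\zeta P_i(t+\zeta_i)-m\rho .\tag{9}$$

**Stage 2: exact correction.** For each bidder $i$, form a list of $k$ opponent profiles: the reported $v_{-i}$ and $k-1$ fresh samples from $F_{-i}$. Let $Z_{ij}(t)\ge\rho$ be the average of $\bar x_{ij}(t,\cdot)$ over this list. Call the list *good* if
$$Z_{ij}(t)\ge\bar X_{ij}(t)\qquad\text{for all }j\text{ and all }t\in[0,1]^m .$$

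If her list is not good, bidder $i$ receives nothing and pays nothing. If it is good, she receives item $j$ with probability
$$\bar x_{ij}(v)\,\frac{\bar X_{ij}(v_i)}{Z_{ij}(v_i)} .$$
She pays the fraction $\bar P_i(v_i)/(v_i\cdot\bar X_i(v_i))$ of her reported value for this allocation, with $0/0=0$. The allocation is at most $\bar x$ and the fraction is at most 1. So the auction is feasible and IR.

**Truthfulness.** Condition on Stage 1, and suppose the other bidders report truthfully. The $k$ entries of bidder $i$'s list are then i.i.d. Given the unordered list, the real opponent profile is a uniformly random entry. Both $Z_{ij}$ and goodness depend only on the unordered list, and not on her report.

Given a good list, her expected allocation from reporting $t$ is therefore exactly $\bar X_i(t)$, and her expected payment is exactly $\bar P_i(t)$. Her interim menu is
$$\Pr[\text{good}]\cdot(\bar X_i,\bar P_i),$$
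which is truthful. This holds whether or not (8) does.

**Revenue.** Averaging a $[0,1]$-valued function over $\zeta$ makes it $(1/\rho)$-Lipschitz. In particular, $\bar x_{ij}$ and $\bar X_{ij}$ are $(1/\rho)$-Lipschitz.

By construction, $\mathbb E_{\hat F_{-i}}\bar x_{ij}(t,\cdot)=\bar X_{ij}(t)+\rho$. So under (8),
$$\mathbb E_{F_{-i}}\bar x_{ij}(t,\cdot)\ge\bar X_{ij}(t)+\rho/2\qquad\text{for all }t .$$
Apply Hoeffding's inequality with deviation $\rho/4$ on an $\ell_1$-net of $[0,1]^m$ of mesh $\rho^2/16$. With $k=O(m\rho^{-2}\log(m/\rho))$, each list is good with probability at least $1-\rho$.

The function $t\mapsto\mathbb E_\zeta P_i(t+\zeta_i)$ is $(2m/\rho)$-Lipschitz. By (8) and (9), the expected revenue is at least $\mathrm{OPT}^B(G)-\mathrm{poly}(n,m)\rho$ whenever (8) holds. In that case we also have $W(F,G)\le\rho^3+nm\rho$. By (7), the overall expected revenue is at least
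$$\mathrm{OPT}^B(F)-\mathrm{poly}(n,m)\,\rho^{1/8}.$$
Taking $\rho=(\eta/\mathrm{poly}(n,m))^8$ proves Theorem 3. ∎

## 6. What remains open

The bounds on moment complexity differ by one exponential. Theorem 1(c) uses correlation among one bidder's values. For fully independent priors, the sample complexity of competing with the exact DSIC optimum is finite by Theorem 2, but I do not know whether it is polynomial. As in [GW], the positive results concern information and make no claim about running time.
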